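\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{{\mathbb{R}^N}}
\newcommand{\de}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\A}{{\mathcal A}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\bH}{{\mathbf H}}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\title[Infinitely many bound states]{Infinitely many bound states for nonlinear Schr\"odinger equations with obstacles and short range potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nonlinear Schr\"odinger equations in exterior domains, or with potentials, describe solitary waves in presence of an obstacle or of an impurity. We prove that the subcritical Dirichlet problem for $-\Delta u+V(x)u=|u|^{p-1}u$ has infinitely many solutions in $\RN$, $N\ge2$, and in every smooth exterior domain, whenever the positive potential $V$ tends to $1$ like $e^{-\gamma|x|}$, $\gamma>2$. No symmetry, smallness or sign condition is required. If the perturbation has a sign, a power decay is enough. In particular, for $V\equiv1$ every exterior domain carries sign-changing solutions of arbitrarily large energy.
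\end{abstract}

\maketitle

\section{Introduction}

Solitary waves in Kerr media and in attractive Bose--Einstein condensates are described by the solutions of
\begin{equation}\label{P}\tag{$\mathcal P$}
-\Delta u+V(x)u=|u|^{p-1}u\quad\text{in }\Omega,\qquad u\in H^1_0(\Omega).
\end{equation}
Here $N\ge2$, $p>1$, $p<\frac{N+2}{N-2}$ if $N\ge3$, $\Omega$ is $\RN$ or the exterior of a bounded obstacle, and $V$ has a positive limit at infinity, which we normalize to $1$. In a bounded domain such a problem has infinitely many solutions, because its functional is even. The same is true in a radial setting (cf. \cite{St,BeL}). Without symmetry compactness is lost, and the multiplicity question has been studied since the eighties; we refer to the survey of G.~Cerami \cite{Ce}.

Consider first an obstacle and $V\equiv1$. V.~Benci \& G.~Cerami \cite{BC} showed that there is no ground state, and found a positive solution when the obstacle is small. A.~Bahri \& P.L.~Lions \cite{BL} removed the smallness condition and allowed exponentially decaying perturbations of the coefficients; see also A.~Bahri \& Y.Y.~Li \cite{BLi}. Sign-changing solutions were obtained, under symmetry assumptions on $\Omega$, by G.~Cerami \& M.~Clapp \cite{CC} and by M.~Clapp \& D.~Salazar \cite{CS}.

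Let now $\Omega=\RN$. For potentials satisfying, among other conditions, $V\le1-ce^{-\gamma|x|}$, M.~Clapp \& T.~Weth \cite{CW} and K.~Perera \cite{Pe} found respectively $N/2+1$ and $N-1$ pairs of solutions. G.~Cerami, G.~Devillanova \& S.~Solimini \cite{CDS} obtained infinitely many solutions when $V$ increases to its limit more slowly than any exponential and its radial derivative controls the tangential ones. When $V$ tends slowly to its limit from above, infinitely many positive solutions are known under various hypotheses (see \cite{WY,CPS,AW,DWY,MP,HLWW}). All these results on infinitely many solutions rely on a long tail of the potential. They do not apply to an obstacle, nor to a compactly supported $V-1$. To our knowledge the question was open in both cases, and for a general obstacle not even one sign-changing solution was known.

In this paper we answer it. Our standing assumptions are:
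\begin{itemize}
\item[{\bf ($\mathbf\Omega$)}] $\Omega$ is connected, and $\RN\setminus\Omega$ is the closure of a bounded smooth open set, possibly empty;
\item[{\bf (V)}] $V\in L^\infty(\Omega)$ and $\inf V>0$.
\end{itemize}
The energy of a solution is the value of
\[
I(u)=\frac12\int\big(|\n u|^2+Vu^2\big)-\frac1{p+1}\int|u|^{p+1},
\]
and $c_\infty$ is the ground state energy for $\Omega=\RN$, $V\equiv1$. We prove two theorems.

\begin{theorem}\label{th1}
Assume {\bf ($\mathbf\Omega$)}, {\bf (V)} and $|V(x)-1|\le Ce^{-\gamma|x|}$ for some $\gamma>2$. Then \eqref{P} has infinitely many solutions. More precisely, it has infinitely many positive solutions with energy less than $2c_\infty$, or a sequence of sign-changing solutions whose energy diverges.
\end{theorem}

\begin{theorem}\label{th2}
There exists $M=M(N,p)$ with the following property. Assume {\bf ($\mathbf\Omega$)}, {\bf (V)}, $|V(x)-1|\le C|x|^{-M}$, and one of these conditions:
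\begin{itemize}
\item[(a)] $V\ge1$ in $\Omega$;
\item[(b)] $V\le1$ and $\Omega=\RN$;
\item[(c)] $V(x)\le1-ce^{-\gamma|x|}$ for large $|x|$, with $c>0$ and $0<\gamma<2$.
\end{itemize}
Then \eqref{P} has a sequence of sign-changing solutions whose energy diverges.
\end{theorem}

\begin{corollary}
In every domain satisfying {\bf ($\mathbf\Omega$)}, the equation $-\Delta u+u=|u|^{p-1}u$ has sign-changing solutions in $H^1_0(\Omega)$ of arbitrarily large energy.
\end{corollary}

\begin{remark}
We do not optimize $M$. We also leave open the case in which $V-1$ changes sign near infinity and decays more slowly than in Theorem \ref{th1}.
\end{remark}

We use a Liapunov--Schmidt reduction, as does A.~Pomponio \cite{Po} for coupled Schr\"odinger systems, set in the perturbation method of \cite{AB,AMS}. There, two solutions of uncoupled problems are placed at an intermediate distance, so that their interaction is negligible. The second derivative of the functional is inverted by cutting between them, and a finite dimensional function determined by the potentials selects their position. Our scheme resembles this one, and uses none of the statements of \cite{Po}.

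Problem \eqref{P} has no small parameter, so the separation must come from the shape of the two pieces. The first piece is a solution $u_0$ of \eqref{P}, possibly zero. The second is a \emph{frame}: a solution of the limit equation whose bumps lie along two large concentric octagons joined by spokes, and which leaves room for the obstacle. Solutions of this kind are due to M.~Musso, F.~Pacard \& J.~Wei \cite{MPW} (see also \cite{AMPW}), and their nondegeneracy to W.~Ao, M.~Musso \& J.~Wei \cite{AMW}, who also suggested using them in further constructions. We need a variant with a very large hole and a quantitative nondegeneracy, which we prove in full. If $\ell$ is the distance between consecutive bumps, the frame withstands perturbations of size $e^{-C\ell}$, while the radius of its hole is exponentially large in $\ell$. So it moves as a rigid body, and only its position has to be found.

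For Theorem \ref{th2} we take $u_0=0$ and use a topological argument, based on the symmetry of the frame and not of the data. In Theorem \ref{th1} the force exerted by the potential has no sign. We then take $u_0>0$, whose attraction on the frame dominates that force. As in multibump constructions \cite{CR}, either there are already infinitely many solutions, or $u_0$ is isolated and this replaces its nondegeneracy. A nondegenerate solution was glued to far bumps, in a symmetric setting, in \cite{GMPY}.

Section 2 contains some preliminaries and the discrete model of the frame, which becomes a solution in Section 3. Sections 4 and 5 are devoted to the Liapunov--Schmidt reduction and to the estimates of the reduced functional. The theorems are proved in Section 6.

\begin{center}{\bf Notation}\end{center}
\begin{itemize}
\item $f(t)=|t|^{p-1}t$, $q=\min\{1,p-1\}$, $\theta=(1+q)/2$, $\kappa=\min\{q/2,1/10\}$.
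\item We set $V=2$ outside $\Omega$ and $h=V-1$. Thus $I$ is defined on $H^1=H^1(\RN)\supset H=H^1_0(\Omega)$. When $h=0$ it is denoted by $I_\infty$.
\item $(\cdot\mid\cdot)$ and $\|\cdot\|$ are the scalar product and the norm of $H^1$, $(u\mid v)_V=(u\mid v)+\int huv$, and $|\cdot|_s$ is the $L^s$ norm.
\item $L_v$ is the operator on $H^1$ given by $(L_va\mid b)=D^2I_\infty(v)[a,b]$.
\item $y=(y',y'')\in\R^2\times\R^{N-2}$ (ignore $y''$ if $N=2$), $\hat x=x/|x|$, and $\varrho$ is the rotation of $y'$ by $\pi/4$.
\item The integer $n$ is always large, and $C,c$ are positive constants independent of $n$. We write $a\lesssim b$ if $|a|\le n^Cb$ for large $n$, with $C=C(N,p)$.
\end{itemize}

\section{Some preliminaries}

Let $W$ be the positive radial solution of
\begin{equation}\label{lim}
-\Delta u+u=f(u),\qquad u\in H^1.
\end{equation}
By \cite{GNN,K}, $W$ is decreasing and is the only positive solution up to translations, and $\ker L_W$ is spanned by the $\de_aW$. Moreover $t^{(N-1)/2}e^tW(t)$ has a positive limit, $W'/W\to-1$, and $|D^jW|\le CW$ for $j\le3$.

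Let $G$ be the Green function of $1-\Delta$. If $|\mu|\le e^{-(1+\nu)|x|}$, $\nu>0$, then $|G*\mu|+|\n G*\mu|\le C_\nu W$. By dominated convergence, as $|x|\to\infty$ and uniformly in $\mu$,
\begin{equation}\label{conv}
G*\mu=(a_\mu(\hat x)+o(1))G,\quad \n G*\mu=-(a_\mu(\hat x)\hat x+o(1))G,
\end{equation}
where $a_\mu(e)=\int e^{e\cdot x}\mu(x)\,dx$.

Distinguishing the cases $|b|\le|a|/2$ and $|b|>|a|/2$, one checks that for bounded $a,b\in\R$
\begin{gather}
\begin{split}
|a||f'(a+b)-f'(a)|&+|f(a+b)-f(a)-f(b)|\\
&\le C\min\{|a||b|^q,|a|^q|b|\}\le C|ab|^\theta,
\end{split}\label{f1}\\
|a||f(a+b)-f(a)-f'(a)b-f(b)|\le C|ab|^{1+q/2}.\label{f2}
\end{gather}
By the Sobolev inequality, both $I$ and $I_\infty$ satisfy
\begin{equation}\label{hol}
\|D^2I(v+\psi)-D^2I(v)\|\le C\|\psi\|^q\quad\text{if }|v|_\infty\le C,\ \|\psi\|\le1.
\end{equation}
We also use the usual subcritical bootstrap: if $\|\phi\|\le1$ and $|\Delta\phi|\le C(|\phi|+|\phi|^p)+t$ with $t\le1$, then $|\phi|_\infty\le C(\|\phi\|+t)$.

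\begin{lemma}\label{le:dec}
Let $O$ be open, $t\ge1$ and $O_t=\{x\in O:\dist(x,\de O)>t\}$. For all $v\in H^1(O)$,
\[
\|v\|_{H^1(O_t)}\le\|(1-\Delta)v\|_{H^{-1}(O)}+Ce^{-t/2}\|v\|_{H^1(O)}.
\]
\end{lemma}

\begin{proof}
The projection of $v$ on $H^1_0(O)$ has norm $\|(1-\Delta)v\|_{H^{-1}(O)}$. Subtracting it, we may suppose $\Delta v=v$. Let $k=e^{\min\{\dist(x,\de O),t\}/2}-1$. Testing with $k^2v$ gives $\|kv\|^2=\int|\n k|^2v^2\le\frac12\int(k^2+1)v^2$. Hence $\|kv\|^2\le\int_Ov^2$.
\end{proof}

The interaction of two bumps is $\Psi(|x|)=(W^p*W)(x)$. Since $(1-\Delta)\Psi=W^p*W^p$, variation of constants shows that $\Psi-c_0G$ and its first two derivatives are $O(e^{-(1+c)t})$, for some $c_0>0$. Consequently $-\Psi'\sim c\,t^{-(N-1)/2}e^{-t}$ and
\begin{equation}\label{lam}
\lambda(t):=-\frac{t\Psi''(t)}{\Psi'(t)}=t+\frac{N-1}2+o(1).
\end{equation}
Also, the derivatives of $\Psi(|x|)$ up to the third order are $O(e^{-|x|})$.

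We now define the frame. Let $s=\sin(\pi/8)<1/2$. For large $t$ define $t'>t$ by $\Psi'(t')=2s\Psi'(t)$. Then $t'-t\to-\log(2s)>0$. Let $\Lambda\ge2$. On the interval $[\Lambda\log n,2\Lambda\log n]$ the function $nt/(2st')$ varies by more than $cn/\log n$. So there is $\ell$ in this interval for which $m=n\ell/(2s\ell')$ is an integer. Put
\[
\rho=n\ell/(2s)=m\ell'.
\]
The exponents hidden in $\lesssim$ will not depend on $\Lambda$. We fix $\Lambda=\Lambda(N,p)$ so large that the finitely many quantities $n^Ce^{-c\ell}$ of Section 3 tend to zero.

In the plane $y''=0$ take the regular octagons with vertices $\rho r_j$ and $2\rho r_j$, where $r_j=\varrho^je_1$, and the eight spokes $[\rho r_j,2\rho r_j]$. Divide each inner side into $n$ \emph{bonds} of length $\ell$, each outer side into $2n$ bonds of length $\ell$, and each spoke into $m$ bonds of length $\ell'$. Let $P^0_1,\dots,P^0_K$ be the endpoints of the bonds, so that $n\le K\le Cn$. The signs $\sigma_i$ are $+1$ on the inner octagon and on the closed spokes, and they alternate along the outer sides. All the angles are at least $3\pi/8$, and $2\sin(3\pi/16)>1.1$. Hence two points which do not form a bond are at distance at least $1.1\ell$.

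For $P\in(\RN)^K$ set
\[
\mathcal E(P)=-\sum_{\text{bonds }\{i,j\}}\sigma_i\sigma_j\Psi(|P_i-P_j|).
\]
Then $\n\mathcal E(P^0)=0$: the forces cancel inside each segment, and they cancel at the sixteen vertices because $\Psi'(\ell')=2s\Psi'(\ell)$. Let $\bH=D^2\mathcal E(P^0)$.

Let $\mathfrak m$ be the space of the fields $X(x)=Sx+b$, with $S$ skew-symmetric and $S_{ij}=0$ for $i,j\ge3$, and put $|X|=|S|+|b|$. The space $\cK=\{(X(P_i^0))_i:X\in\mathfrak m\}$ has dimension $3N-3$. By invariance, $\cK\subset\ker\bH$.

\begin{lemma}\label{le:rig}
For all $\xi\in(\RN)^K$ we have $\dist(\xi,\cK)\lesssim e^\ell|\bH\xi|$.
\end{lemma}

\begin{proof}
It suffices to find coordinates, with transition matrix and inverse of norm $\lesssim1$, in which the form $\bH$ has nullity $3N-3$ and nonzero eigenvalues of modulus $\gtrsim e^{-\ell}$. A bond of length $t$ and direction $e$ contributes
\[
\sigma_i\sigma_j\frac{|\Psi'(t)|}{t}Q_{e,t}(\xi_i-\xi_j),\qquad Q_{e,t}(v)=|v|^2-(1+\lambda(t))(v\cdot e)^2.
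\]
Split $\xi$ into a part vanishing at the vertices and a part which is affine on each side and spoke. The coefficients are constant along each segment, so the two parts are $\bH$-orthogonal. On the first part $\bH$ is a direct sum of multiples of one-dimensional discrete Dirichlet forms, and its eigenvalues have modulus $\gtrsim e^{-\ell}$.

The second part is determined by its values $\alpha_j,\beta_j$ at $\rho r_j,2\rho r_j$. Let $t_j$ be the direction of $r_{j+1}-r_j$ and
\[
\mathsf A(\alpha)=\frac1{4s^2}\sum_jQ_{t_j,\ell}(\alpha_{j+1}-\alpha_j),\qquad \mathsf B(\alpha)=\sum_jQ_{r_j,\ell'}(\alpha_j).
\]
Up to the factor $|\Psi'(\ell')|/\rho$, the form equals
\[
\mathsf A(\alpha)-\tfrac12\mathsf A(\beta)+\mathsf B(\beta-\alpha)=\tfrac12\mathsf A(2\alpha-\beta)-(\mathsf A-\mathsf B)(\beta-\alpha).
\]
So we only have to study $\mathsf A$ and $\mathsf A-\mathsf B$. We use the Fourier modes $e^{\mathrm ijk\pi/4}$, $-3\le k\le4$, and drop a common factor $8$.

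In each of the $N-2$ directions normal to the plane, $\mathsf A=\sin^2(k\pi/8)/s^2$ and $\mathsf B=1$. Thus $\mathsf A$ vanishes only for $k=0$, and $\mathsf A-\mathsf B$ only for $k=\pm1$.

In the plane write $\alpha_j=(ar_j-\mathrm ia'r_j^\perp)e^{\mathrm ijk\pi/4}$. Set $\mathsf b=\sin\frac{k\pi}8\cot\frac\pi8$, $\mathsf c=\cos\frac{k\pi}8$, $\lambda=\lambda(\ell)$ and $\lambda'=\lambda(\ell')$. The components of $\alpha_{j+1}-\alpha_j$ along and across $t_j$ have moduli $2s|\mathsf ca+\mathsf ba'|$ and $2s|\mathsf ba+\mathsf ca'|$. Hence
\begin{gather*}
\mathsf A=|\mathsf ba+\mathsf ca'|^2-\lambda|\mathsf ca+\mathsf ba'|^2,\qquad \mathsf B=|a'|^2-\lambda'|a|^2,\\
\det\mathsf A=-\lambda(\mathsf b^2-\mathsf c^2)^2,\qquad\det(\mathsf A-\mathsf B)=-\lambda\lambda'\mathsf b^2+O(\ell).
\end{gather*}
So $\mathsf A$ is degenerate only for $k=\pm1$, when it equals $(1-\lambda)\mathsf c^2|a\pm a'|^2$. The form $\mathsf A-\mathsf B$ is degenerate only for $k=0$, when it equals $(\lambda'-\lambda)|a|^2$, and $\lambda'-\lambda\to-\log(2s)\ne0$ by \eqref{lam}. All entries are $O(\ell)$, so the nonzero eigenvalues stay away from zero. The total nullity is $3(N-2)+3$.
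\end{proof}

\section{A nondegenerate solution of the limit equation}

For $|P-P^0|\le1$ we set $W_i=W(\cdot-P_i)$ and $W_P=\sum\sigma_iW_i$.

\begin{theorem}\label{th:U}
For large $n$ there exist a $\varrho$-invariant configuration $P$, with $|P-P^0|\to0$, and a $\varrho$-invariant solution $U=W_P+\phi$ of \eqref{lim}, with $\|\phi\|+|\phi|_\infty\lesssim e^{-\theta\ell}$. Moreover $T:=\{X\cdot\n U:X\in\mathfrak m\}$ is the kernel of $L_U$, and
\begin{equation}\label{gap}
\|X\cdot\n U\|\ge c|X|\quad(X\in\mathfrak m),\qquad\|L_Uv\|\ge e^{-2\ell}\|v\|\quad(v\perp T).
\end{equation}
\end{theorem}

\begin{proof}
\textsc{Step 1: basic estimates.} Let $Z_{ia}=-\sigma_i\de_aW_i$ and $Z\xi=\sum\xi_{ia}Z_{ia}$. Let $\Pi$ be the projection onto the orthogonal complement of the range of $Z$. Note that $Z^*Z=c\,\mathrm{Id}+o(1)$. For fixed $t>0$ and $i\ne j$, the supremum and the integral of $(W_iW_j)^t$ are $\lesssim e^{-t\ell}$. Writing the integrands as products of three such factors, we get for distinct $i,j,k$
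\begin{equation}\label{three}
\int W_i(W_jW_k)^\theta+\int W_k^qW_iW_j\lesssim e^{-(1+q/2)\ell}.
\end{equation}
By \eqref{f1}, $|f(W_P)-\sum f(\sigma_iW_i)|\le C\sum_{i\ne j}(W_iW_j)^\theta$, and so $\|\n I_\infty(W_P)\|\lesssim e^{-\theta\ell}$. With $v_1=\sigma_iW_i$ and $v_2=W_P-v_1$,
\[
DI_\infty(W_P)[Z_{ia}]=\int\big(f(v_1)+f'(v_1)v_2-f(v_1+v_2)\big)Z_{ia}.
\]
By \eqref{f2}, \eqref{f1} and \eqref{three}, this equals
\[
-\sum_{j\ne i}\sigma_j\int W_j^pZ_{ia}=-\sum_{j\ne i}\sigma_i\sigma_j\de_{P_{ia}}\Psi(|P_i-P_j|)
\]
up to an error $\lesssim e^{-(1+q/2)\ell}$. Discarding the pairs which are not bonds, we obtain
\begin{equation}\label{force}
Z^*\n I_\infty(W_P)-\n\mathcal E(P)\lesssim e^{-(1+\kappa)\ell}.
\end{equation}

Let now $v=W_P+\phi$, with $\|\phi\|+|\phi|_\infty\lesssim e^{-\theta\ell}$. The minimum in \eqref{f1} is subadditive in $|b|$, so $|f'(v)-f'(W_i)|W_i\le C\sum_{j\ne i}(W_iW_j)^\theta+C|\phi|$. Therefore
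\begin{equation}\label{LZ}
\|L_vZ_{ia}\|\le|(f'(v)-f'(W_i))Z_{ia}|_2\lesssim e^{-\theta\ell}.
\end{equation}
We claim that
\begin{equation}\label{inv0}
\|\Pi L_v\psi\|\ge c\|\psi\|\quad\text{if }\psi=\Pi\psi.
\end{equation}
Take $\chi_0,\dots,\chi_K$ with $\sum\chi_i^2=1$ and $|\n\chi_i|\le C/\ell$, such that for $i\ge1$ the function $\chi_i$ is $1$ on $B_{\ell/4}(P_i)$ and vanishes outside $B_{\ell/3}(P_i)$. Let $L_0=\mathrm{Id}$, $L_i=L_{W_i}$ and $k=\sum\chi_iL_i(\chi_i\psi)$. Then $\|k\|\le C\|\psi\|$. On the support of $\chi_i$ we have $f'(v)-f'(W_i)=o(1)$, where $W_0=0$. Hence
\[
(L_v\psi\mid k)=\sum\|L_i(\chi_i\psi)\|^2+o(\|\psi\|^2)\ge c\|\psi\|^2.
\]
The last inequality follows from the nondegeneracy of $W$, since $(\chi_i\psi\mid Z_{ia})=O(e^{-\ell/5}\|\psi\|)$. Together with \eqref{LZ}, this proves \eqref{inv0}.

\textsc{Step 2: existence.} By \eqref{inv0}, \eqref{hol} and the contraction principle, there is a unique small $\phi_P=\Pi\phi_P$ with $\Pi\n I_\infty(W_P+\phi_P)=0$. It is continuous in $P$, and $\|\phi_P\|\lesssim e^{-\theta\ell}$. Since $\n I_\infty(W_P+\phi_P)=Z\xi$ with $|\xi|\lesssim e^{-\theta\ell}$, the bootstrap gives $|\phi_P|_\infty\lesssim e^{-\theta\ell}$. It remains to find a zero of $Y(P)=Z^*\n I_\infty(W_P+\phi_P)$. By \eqref{LZ}, the presence of $\phi_P$ changes \eqref{force} by a term $\lesssim e^{-2\theta\ell}$. Thus
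\[
Y(P^0+\xi)-\bH\xi\lesssim e^{-\ell}(|\xi|^2+e^{-\kappa\ell}).
\]
The product of the symmetry group of the octagon with $O(N-2)$ acts on $(\RN)^K$ by moving and relabelling the points. It preserves $P^0$ and the signs. By uniqueness $Y$ is equivariant, and so is $\bH$. The invariant space $\cK$ contains no nonzero fixed vector, so the space $\mathcal S$ of fixed vectors is orthogonal to $\cK$. By Lemma \ref{le:rig}, $\bH$ has on $\mathcal S$ an inverse of norm $\lesssim e^\ell$. Hence the map $\xi\mapsto\xi-\bH^{-1}Y(P^0+\xi)$ sends $\{\xi\in\mathcal S:|\xi|\le e^{-\kappa\ell/2}\}$ into itself. Brouwer's theorem gives a zero $P$ of $Y$, with $|P-P^0|\lesssim e^{-\kappa\ell}$. This defines $U$.

\textsc{Step 3: nondegeneracy.} We first show that
\begin{equation}\label{hess}
\|Z^*L_UZ-\bH\|\lesssim e^{-(1+\kappa)\ell}.
\end{equation}
At each point all the bumps but the nearest one are $O(e^{-\ell/2})$, so $|f'(U)-\sum f'(W_k)|_\infty\lesssim e^{-q\ell/2}$. By \eqref{three}, for $i\ne j$ the entry $\int(f'(W_i)-f'(U))Z_{ia}Z_{jb}$ equals, up to an error $\lesssim e^{-(1+q/2)\ell}$,
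\[
-\int f'(W_j)Z_{ia}Z_{jb}=-\sigma_i\sigma_j\de_{P_{ia}}\de_{P_{jb}}\Psi(|P_i-P_j|).
\]
This proves \eqref{hess} for the blocks $i\ne j$. Next, $L_U\de_bU=0$ and \eqref{LZ} give
\[
\sum_j(L_UZ_{ia}\mid Z_{jb})=\int(f'(W_i)-f'(U))Z_{ia}\de_b\phi\lesssim e^{-2\theta\ell}.
\]
The corresponding sums vanish for $\bH$, so \eqref{hess} holds for the diagonal blocks too.

Since $W$ is radial, $X\cdot\n U=-Z\xi_X+X\cdot\n\phi$, where $\xi_X=(X(P_i))_i$. Here $|\xi_X|\ge c|X|$ and $Z^*(X\cdot\n\phi)\lesssim e^{-\theta\ell}|X|$. This gives the first inequality in \eqref{gap}, and $\dim T=3N-3$.

By invariance $T\subset\ker L_U$. Suppose that the spectral subspace of $L_U$ for $[-e^{-2\ell},e^{-2\ell}]$ is larger than $T$. Then it contains a unit vector $v=Z\xi+\Pi v$ with $\xi\perp\cK$. By \eqref{inv0} and \eqref{LZ}, $\|\Pi v\|\lesssim e^{-\theta\ell}$. Hence $|\xi|\ge c$ and $Z^*L_UZ\xi\lesssim e^{-2\theta\ell}$. Now \eqref{hess} gives $\bH\xi\lesssim e^{-(1+\kappa)\ell}$, which contradicts Lemma \ref{le:rig}.
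\end{proof}

Let $\delta(x)=\min_i|x-P_i|$, and let $\delta^-$ be the same minimum over the indices with $\sigma_i=-1$.

\begin{lemma}\label{le:pt}
Fix $\nu\in(0,1)$ and $B>0$. For large $n$, if $v=U$ or $v$ is a unit vector of $T$,
\begin{equation}\label{pt}
|v|+|\n v|\le C_\nu e^{-(1-\nu)\delta},\qquad U^-\le C_\nu e^{-(1-\nu)\delta^-}.
\end{equation}
Moreover, for all $t>0$, the set $\{\delta<B\ell,\ |U|<tW(\delta)\}$ has measure at most $C_BK\ell^Nt$.
\end{lemma}

\begin{proof}
We have $|v|_\infty\le C$, and $f'(U)\le\nu/2$ where $\delta$ exceeds a suitable constant. There we compare $|v|$ with the supersolution $\sum e^{-(1-\nu/2)|x-P_i|}$ of $-\Delta+1-\nu/2$. This sum is at most $C_\nu e^{-(1-\nu)\delta}$, because the points are separated. The gradient bound follows by elliptic estimates. For $U^-$ we argue in the same way, using only the negative bumps.

The function $(1-\Delta)\phi=f(U)-\sum f(\sigma_iW_i)$ is both $\lesssim e^{-\theta\ell}$ and $\lesssim e^{-(1+q/2)\delta}$. So it is $\lesssim e^{-c\ell}\sum e^{-(1+c)|x-P_i|}$, with $c=c(p)$. Convolving with $G$ gives $|\phi|+|\n\phi|=o(W(\delta))$. We claim that
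\begin{equation}\label{nod}
|U|+|\n U|\ge c_BW(\delta)\quad\text{on }\{\delta\le2B\ell\}.
\end{equation}
In this region the bumps with $|x-P_i|>\delta+\ell$ contribute $o(W(\delta))$, and the others are bounded in number. In particular $|U|\le C_BW(\delta)$.

Suppose that \eqref{nod} fails along a sequence of points $x$. Then $\delta(x)\to\infty$. Up to a subsequence, $W_i(x)/W(\delta(x))\to a_i$, with $\max a_i=1$, and the directions of $x-P_i$ converge to unit vectors $\vartheta_i$. We keep only the indices with $a_i>0$, for which $|x-P_i|=\delta(x)+O(1)$. Their vectors $\vartheta_i$ are distinct, since $\delta(x)\le2B\ell$, and
\[
\sum\sigma_ia_i=0,\qquad\sum\sigma_ia_i\vartheta_i=0.
\]
A unit vector is not a convex combination of other unit vectors. Hence two of these indices have $\sigma_i=-1$. Let $a,b$ be the corresponding points of $P^0$. They lie on the same outer side or on adjacent ones.

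If $z\in[a,b]$, then $|x-z|^2+|z-a||z-b|$ is a convex combination of $|x-a|^2$ and $|x-b|^2$. On the same side, we take as $z$ a point of $P^0$ between $a$ and $b$. On adjacent sides, we take the point $z$ where $[a,b]$ crosses the spoke, so that $|z-a||z-b|\ge\ell^2\sin^2(3\pi/8)$. Then we apply the same identity to the bond containing $z$, for which the product is at most $\ell'^2/4$. In both cases some point $P_j^0$ satisfies
\[
|x-P_j^0|^2\le\max\{|x-a|^2,|x-b|^2\}-\ell^2/2\le\delta(x)^2+O(\ell)-\ell^2/2.
\]
This contradicts the definition of $\delta$, and \eqref{nod} follows.

Finally, cover $\{\delta<B\ell\}$ with $C_BK\ell^N$ unit balls $B_1(x_0)$. On each of them $v=U/W(\delta(x_0))$ is bounded in $C^{1,1/2}$ and satisfies $|v|+|\n v|\ge c_B$. Hence $\{|v|<t\}$ has measure at most $C_Bt$ there.
\end{proof}

\section{Invertibility of $D^2I$ on $H_g$}

If $h=0$, then $\Omega=\RN$ and the functions $U$ prove both theorems. So we assume $h\ne0$ and $h\to0$ at infinity. Fix $R_0$ with $\RN\setminus\Omega\subset B_{R_0-1}$ and $\int_{B_{R_0}}|h|>0$. Fix a smooth function $\chi$, $0\le\chi\le1$, which vanishes near $\RN\setminus\Omega$ and equals $1$ outside $B_{R_0}$.

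Let $u_0$ be a solution of \eqref{P}, possibly zero. The kernel $\cN$ of $D^2I(u_0)$ on $H$ is finite dimensional. Let $\cN^\perp$ be its complement in $H$ with respect to $(\cdot\mid\cdot)_V$. By the implicit function theorem, for $z$ in a small ball of $\cN$ there is $u_z\in u_0+z+\cN^\perp$, of class $C^1$ in $z$, such that $DI(u_z)=0$ on $\cN^\perp$. Moreover $D^2I(u_z)$ is uniformly invertible on $\cN^\perp$. The function $\varphi(z)=I(u_z)$ is $C^2$, and
\[
-\Delta u_z+Vu_z-f(u_z)=f'(u_0)\n\varphi(z)\quad\text{in }\Omega.
\]
By the bootstrap, $u_z\to u_0$ uniformly as $z\to0$. By comparison, for every $\nu>0$,
\begin{equation}\label{ptz}
|v|+|\n v|\le C_\nu e^{-(1-\nu)|x|}\quad\text{if $v=u_z$ or $v$ is a unit vector of $\cN$}.
\end{equation}

We identify $g=(y,R)\in\cG:=\RN\times SO(N)$ with the map $x\mapsto Rx+y$, and we set $v_g=v\circ g$. The distance from the origin to the bumps of $U_g$ is $d=\delta(y)$, and
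\begin{equation}\label{tri}
|x|+\delta_g(x)\ge d.
\end{equation}
For a large constant $A$ we define the open set of admissible positions
\[
\A=\{g\in\cG:\mathfrak a(g)<e^{-A\ell}\},\qquad\mathfrak a(g)=\int_{\{\delta_g<3A\ell\}}|h|.
\]
If $g\in\A$, then $B_{R_0}\not\subset\{\delta_g<3A\ell\}$, and so $d\ge3A\ell-R_0$.

We write $\eps=e^{-cA\ell}$, where $c=c(N,p)$ may decrease finitely many times. We fix $A=A(N,p)\ge3$ so large that the powers of $\eps$ below absorb all the factors $e^{C\ell}$, $C=C(N,p)$, which multiply them. All the estimates are uniform in $z$ and $g\in\A$.

For $v\in H^1$ define $\cR v\in\cN^\perp$ by $(\cR v\mid k)_V=(v\mid k)$ for all $k\in\cN^\perp$. It differs by $O(|hv|_2)$ from the $(\cdot\mid\cdot)_V$-projection of $v$ on $\cN^\perp$, and $\chi v\in H$. Hence
\begin{equation}\label{R}
\|\cR v-v\|\le C\Big(\|v\|_{H^1(B_{R_0})}+|hv|_2+\sup_{\zeta\in\cN,\ \|\zeta\|\le1}|(v\mid\zeta)_V|\Big).
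\end{equation}
By \eqref{pt}, \eqref{ptz} and \eqref{tri}, this is at most $\eps$ if $v=U_g$, and at most $\eps\|\tau\|$ if $v=\tau_g$ with $\tau\in T$.

Our almost critical points are
\[
w=u_z+\cR U_g,
\]
and we put $\bar w=u_z+U_g$. For $k\in\cN^\perp$ we have $DI(w)[k]=\int(f(u_z)+f(U_g)-f(w))k$. So, by \eqref{f1}, the norm $r$ of $DI(w)$ on $\cN^\perp$ satisfies
\begin{equation}\label{r}
r\le C\big||u_zU_g|^\theta\big|_2+C\|\cR U_g-U_g\|\le\eps.
\end{equation}
In the same way $DI(w)-DI(u_z)=O(\eps)$ on the whole of $H$. Let
\[
H_g=\{\psi\in\cN^\perp:(\psi\mid\tau_g)=0\text{ for all }\tau\in T\}.
\]
A functional $F$ on $H$ which vanishes on $H_g$ has the form
\begin{equation}\label{mult}
F=(\zeta\mid\cdot)_V+(\tau_g\mid\cdot),\qquad\zeta\in\cN,\ \tau\in T.
\end{equation}
Testing with $\cR\tau_g$ and with $\zeta$, we get $\|\tau\|\le C\|F|_{\cN^\perp}\|$ and $\|\zeta\|\le C\|F\|$.

\begin{lemma}\label{le:inv}
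For all $g\in\A$ and $\psi\in H_g$, the norm of $D^2I(w)[\psi,\cdot]$ on $H_g$ is at least $ce^{-2\ell}\|\psi\|$.
\end{lemma}

\begin{proof}
Let $\|\psi\|=1$, and let $\mu$ be the sum of $\eps$ and of the norm in question. By \eqref{hol} and \eqref{mult}, there are bounded $\zeta\in\cN$ and $\tau\in T$ such that, for all $k\in H$,
\begin{equation}\label{lin}
(\psi\mid k)_V-\int f'(\bar w)\psi k=(\zeta\mid k)_V+(\tau_g\mid k)+O(\mu\|k\|).
\end{equation}
Let $t=A\ell$. On $\{\delta_g<t\}\subset\Omega$, the functions $u_z$ and $\zeta$ are $O(\eps)$ in $H^1\cap L^\infty$, and $h$ is $O(\eps)$ in $L^{(p+1)/(p-1)}$. On $\{\delta_g>t/4\}$, the functions $U_g$ and $\tau_g$ are $O(\eps)$ in $H^1\cap L^\infty$. On the intersection of the two sets, therefore, $(1-\Delta)\psi=O(\mu)$ in $H^{-1}$. Lemma \ref{le:dec} gives
\[
\|\psi\|_{H^1(\{t/2<\delta_g<3t/4\})}\le C\mu.
\]
Let $\omega$ be a $1$-Lipschitz cut-off, equal to $1$ for $\delta_g\le t/2$ and to $0$ for $\delta_g\ge3t/4$. Put $\psi_1=\omega\psi$ and $\psi_2=\psi-\psi_1$. We test \eqref{lin} with $\omega k$, $k\in H^1$, and with $(1-\omega)k$, $k\in\cN^\perp$. The terms containing $\n\omega$ are $O(\mu\|k\|)$, so
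\[
L_{U_g}\psi_1=\tau_g+O(\mu),\qquad D^2I(u_z)[\psi_2,\cdot]=O(\mu)\ \text{ on }\cN^\perp.
\]
Up to $O(\eps)$, the function $\psi_1$ is orthogonal to $T_g=\ker L_{U_g}$, and $\psi_2$ belongs to $\cN^\perp$. Projecting the first equation on $T_g^\perp$ and using \eqref{gap}, we get $\|\psi_1\|\le Ce^{2\ell}\mu$. The second one gives $\|\psi_2\|\le C\mu$. Hence $\mu\ge ce^{-2\ell}$.
\end{proof}

\section{The finite dimensional reduction}

For $X\in\mathfrak m$ let $\de_X$ be the derivative along the curve $e^{tX}\circ g$. Thus $\de_Xv_g=(X\cdot\n v)_g$.

\begin{lemma}\label{le:red}
For $g\in\A$ there is a unique $\psi=\psi(z,g)\in H_g$, with $\|\psi\|\le e^{-3\ell/q}$, such that $u=w+\psi$ satisfies
\begin{equation}\label{equ}
DI(u)=(\zeta\mid\cdot)_V+(\tau_g\mid\cdot)\quad\text{on }H
\end{equation}
for some $\zeta\in\cN$ and $\tau\in T$. We have $\|\psi\|+\|\tau\|\le Ce^{2\ell}r$ and $\|\zeta\|\le C$. The function $\Phi(z,g)=I(u)$ is $C^1$, and
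\begin{gather}
\n_z\Phi=\n\varphi(z)+O(\eps),\label{dz}\\
\de_X\Phi=(\tau_g\mid\cR(X\cdot\n U)_g)-((X\cdot\n\tau)_g\mid\psi).\label{dX}
\end{gather}
If $(z,g)$ is a critical point of $\Phi$, then $u$ is a sign-changing solution of \eqref{P} with $I(u)\ge cn$.
\end{lemma}

\begin{proof}
Existence, uniqueness and the bounds follow from the contraction principle, by Lemma \ref{le:inv}, \eqref{hol}, \eqref{r} and \eqref{mult}. By \eqref{pt} and elliptic estimates, the maps $g\mapsto U_g,\tau_g$ are $C^1$ into $H^1$, and $\|X\cdot\n\tau\|\lesssim|X|\|\tau\|$. So $\psi$ is $C^1$, by the implicit function theorem.

The $z$-derivatives of $\psi$ lie in $H_g$. Hence $D_z\Phi=DI(u)[D_zu_z]$, which gives \eqref{dz}. Next, $\de_Xu=\cR(X\cdot\n U)_g+\de_X\psi\in\cN^\perp$. Differentiating $(\psi\mid\tau_g)=0$ with $\tau$ fixed, we obtain \eqref{dX}.

At a critical point choose $X$ with $X\cdot\n U=\tau$. By \eqref{gap}, $|X|\le C\|\tau\|$, and \eqref{dX} becomes $0=(1+O(\eps))\|\tau\|^2$. So $\tau=0$. Then $D_z\Phi=(\zeta\mid\cdot)_V$ on $\cN$, and $\zeta=0$. Since $\|u-\bar w\|\le\eps$, the solution $u$ changes sign, and $I(u)=(\frac12-\frac1{p+1})\|u\|_V^2\ge cK$.
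\end{proof}

We now estimate $\Phi$, first for $u_0=0$. In this case $\cN=\{0\}$, and $\Phi$ depends only on $g$. Set
\[
J=\int|h|U_g^2,\qquad J_0=\|U_g\|^2_{H^1(B_{R_0})}.
\]

\begin{theorem}\label{th:e0}
Let $u_0=0$. Put $F=\Phi-I_\infty(U)$ in case {\rm(a)} of Theorem \ref{th2}, and $F=I_\infty(U)-\Phi$ in cases {\rm(b)} and {\rm(c)}. Then
\[
cJ\le F\le C(J+J_0)\quad\text{on }\A.
\]
\end{theorem}

\begin{proof}
The function $w=\cR U_g$ minimizes $Q(v)=\|v-U_g\|^2+\int hv^2$ on $H$. Let $\eta=w-U_g$ and $E=\|\eta\|^2+\int|h|w^2$. By \eqref{R},
\[
cJ\le E\le C(J+J_0)\le\eps.
\]
On $\{\delta_g<2A\ell\}\subset\Omega$ we have $(1-\Delta)\eta=-hw$. For $k$ supported in this set,
\[
\Big|\int hwk\Big|\le E^{1/2}\Big(\int|h|k^2\Big)^{1/2}\le\eps E^{1/2}\|k\|.
\]
By Lemma \ref{le:dec}, the $H^1$ norm of $\eta$ on $\{\delta_g<A\ell\}$ is at most $\eps E^{1/2}$. Elsewhere $f'(U_g)\le\eps$. Thus $|f'(U_g)\eta|_2\le\eps E^{1/2}$. By \eqref{hol} it follows that $r\le\eps E^{1/2}$, and that
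\[
I(w)=I_\infty(U_g+\eta)+\tfrac12\int hw^2=I_\infty(U)+\tfrac12Q(w)+O(\eps E).
\]
Also $\Phi-I(w)=O(r\|\psi\|+\|\psi\|^2)=O(\eps E)$. Since $|Q(w)|\le E$, it remains to prove that $Q(w)\ge cE$ in case (a), and $Q(w)\le-cE$ in the other cases.

In case (a), $Q(w)=E$. In case (b), $(\eta\mid k)_V=-\int hU_gk$ for all $k\in H^1$. So $E\le CJ$, while $Q(w)\le Q(U_g)=-J$.

In case (c) we take $R_0$ so large that the assumption holds outside $B_{R_0}$. The bump nearest to the origin gives $J\ge ce^{-\gamma d}$. Hence $J_0=o(J)$, by \eqref{pt}. So $E\le CJ$, while $Q(w)\le Q(\chi U_g)\le-J+CJ_0$.
\end{proof}

When $u_0>0$ we keep the origin well inside the hole, namely we take $y$ in
\[
D=\{|y'|\le\rho/10,\ |y''|\le\rho/10\}.
\]

\begin{theorem}\label{th:e1}
Let $V$ be as in Theorem \ref{th1} and $u_0>0$. There is $r_0>0$ such that, for large $n$, $D\times SO(N)\subset\A$, and for $\|z\|\le r_0$ and $g\in D\times SO(N)$
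\[
y'\cdot\n_{y'}\Phi<0\ \text{ if }|y'|=\rho/10,\qquad y''\cdot\n_{y''}\Phi>0\ \text{ if }|y''|=\rho/10.
\]
\end{theorem}

\begin{proof}
For $y\in D$ we have $0.8\rho\le d\le1.1\rho$ and $\delta^-(y)\ge1.7\rho$. Since $\ell=o(\rho)$, the position $g$ is admissible. We write $a\prec b$ if $|a|\le e^{o(\rho)}b$, and $a\approx b$ if $a-b\prec e^{-(1+q/2)d}$. Note that $\frac12+\theta=1+\frac q2$. We use \eqref{pt}, \eqref{ptz} and \eqref{tri} throughout.

\textsc{Step 1: the tail of $u_z$.} For large $|x|$ the function $G+e^{-2|x|}$ is a subsolution of $-\Delta+V$. So $u_0\ge cG$ there. The functions $\mu_z=(1-\Delta)(\chi u_z)$ are bounded by $C_\nu e^{-(1+q-\nu)|x|}$, and they converge a.e.\ to $\mu_0$ as $z\to0$. By \eqref{conv}, $a_{\mu_0}\ge c$. Hence $a_{\mu_z}\ge c/2$ for $\|z\|\le r_0$, and
\begin{equation}\label{tail}
u_z\ge cG,\qquad\n u_z=-(\hat x+o(1))u_z\qquad\text{as }|x|\to\infty,
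\end{equation}
uniformly in $z$.

\textsc{Step 2: the force on the frame.} Let $e$ be a unit vector and let $\de$ be the derivative in the direction $R^{-1}e$, so that $\de U_g=(e\cdot\n U)_g$. The right hand side of \eqref{R} is $\prec e^{-d}$ for $v=U_g$ and $v=\de U_g$. By \eqref{r} and Lemma \ref{le:red},
\[
\|\psi\|+\|u-\bar w\|+\|\tau\|\prec e^{-\theta d},\qquad e\cdot\n_y\Phi\approx(\tau_g\mid\de U_g).
\]
Let $\omega$ be a smooth cut-off with bounded gradient, equal to $0$ for $|x|\le d/2$ and to $1$ for $|x|\ge d/2+1$. Let $\Sigma$ be the shell in between. The norms of $u$ and $\bar w$ in $H^1(\Sigma)$ are $\prec e^{-d/2}$. Equation \eqref{equ} reads
\[
(1-\Delta)u+hu-f(u)=f'(u_0)\zeta+f'(U_g)\tau_g\quad\text{in }\Omega.
\]
In particular $u$ is bounded and of class $H^2$ on the support of $\omega$. We multiply by $\omega\de u$ and integrate. First,
\[
\int\omega f(u)\de u=-\frac1{p+1}\int|u|^{p+1}\de\omega\approx0.
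\]
The $L^2$ norm of $e^{-|x|}(|u|+|\n u|)$ on $\{|x|>d/2\}$ is $\prec e^{-d}$, and the same holds for $\bar w$. So the terms containing $h$ and $\zeta$ are $\approx0$. Since $|\omega\de u-\de U_g|_2\prec e^{-d/2}$, the last term is $\approx\int f'(U_g)\tau_g\de U_g=(\tau_g\mid\de U_g)$. Finally,
\[
\int\omega\,\de u\,(1-\Delta)u=\int_\Sigma\Big((\n u\cdot\n\omega)\de u-\tfrac12(|\n u|^2+u^2)\de\omega\Big).
\]
On the right we can replace $u$ with $\bar w$, with an error $\prec e^{-d/2-\theta d}$. Integrating by parts back, we obtain
\begin{equation}\label{pull}
e\cdot\n_y\Phi\approx\int\omega\,(\mu_z+f(U_g))\,\de\bar w\approx\int\omega f(U_g)\,\de u_z.
\end{equation}
Here $\int\omega\mu_z\de\bar w$ and $\int\omega f(U_g)\de U_g$ have been estimated like the terms containing $\zeta$ and $f(u)$.

\textsc{Step 3: the direction of the force.} By \eqref{tail}, $\omega f(U_g^+)u_z\,dx$ is a positive measure. Its mass $\mathsf m$ is at least $e^{-d-o(\rho)}$, because of the bump nearest to the origin. The contribution of $U_g^-$ to \eqref{pull} is $\prec e^{-1.7\rho}$, hence $o(\mathsf m)$. For each $\nu>0$, the set where $\delta_g>\nu\rho$ or $|x|>d+\nu\rho$ has mass $\prec e^{-d-q\nu\rho}$, hence $o(\mathsf m)$ as well.

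Consider any sequence with $n\to\infty$ and $y/\rho\to\bar y$, and use the variable $\xi=(Rx+y)/\rho$. By \eqref{pull} and \eqref{tail}, up to a subsequence,
\[
-\frac{\n_y\Phi}{\mathsf m}\to\int\frac{\xi-\bar y}{|\xi-\bar y|}\,d\bar\mu(\xi),
\]
where $\bar\mu$ is a probability measure on the points of the rescaled sides and spokes which are nearest to $\bar y$. These points have the form $\xi=(\bar y'+t\mathbf n,0)$, where $t>0$ and $\mathbf n$ maximizes $\mathbf n\cdot\bar y'$ among the outer normals to the sides of the inner octagon. So $(\xi'-\bar y')\cdot\bar y'>0$ if $\bar y'\ne0$, while $(\xi''-\bar y'')\cdot\bar y''=-|\bar y''|^2$. Both inequalities follow.
\end{proof}

\section{A positive solution and proofs of the theorems}

For Theorem \ref{th1} we need a suitable $u_0$. The next lemma is the min-max argument of \cite{BLi} (see also \cite{CP}), stated in terms of critical groups. For Morse theory we refer to \cite{Ch}, and we use rational coefficients.

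\begin{lemma}\label{le:u0}
Under the assumptions of Theorem \ref{th1}, suppose that only finitely many positive solutions have energy less than $2c_\infty$. Then some positive solution $u_0$ is an isolated critical point of $I$ on $H$ with a nontrivial critical group.
\end{lemma}

\begin{proof}
Let $\cM$ be the Nehari manifold, $\cM^a=\cM\cap\{I\le a\}$ and $c_*=\inf_\cM I\le c_\infty$. Sign-changing solutions have energy at least $2c_*$ for \eqref{P}, and at least $2c_\infty$ for \eqref{lim}. For $v\in\cM$ we have $I(tv)=I(v)\frac{(p+1)t^2-2t^{p+1}}{p-1}$. So the critical groups of $I$ are those of $I|_\cM$ shifted by one, and it suffices to work on $\cM$. If $c_*$ is attained, a positive minimizer is isolated and has the required property.

Suppose that $c_*$ is not attained. By \cite{BC,BL}, up to a subsequence and to a vanishing error, a Palais--Smale sequence is the sum of a solution of \eqref{P} and of finitely many solutions of \eqref{lim} translated to infinity, and the energies add up. It follows that $c_*=c_\infty$ and that the Palais--Smale condition holds in $(c_\infty,2c_\infty)$. Moreover minimizing sequences have the form $\pm W(\cdot-\xi_j)+o(1)$, with $|\xi_j|\to\infty$. Hence $\beta(v)=\int\hat x|v|^{p+1}$ does not vanish on $\cM^a$, for some regular value $a\in(c_\infty,2c_\infty)$.

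For $L$ large, $|\xi-Le_1|=2L$ and $t_1,t_2\ge0$ with $t_1+t_2=1$, let
\[
v=\chi\big(t_1W(\cdot-Le_1)+t_2W(\cdot-\xi)\big).
\]
Since $\gamma>2$, the presence of $\chi$ and $h$ changes $\|v\|_V^2$ and $\int v^{p+1}$ by $O(W(L)^2)$. This is $o(\Psi(2L))$, because $N\ge2$. By convexity, $(x+x')^{p+1}\ge x^{p+1}+x'^{p+1}+p(x^px'+xx'^p)$ for $x,x'\ge0$. With $S=\|W\|^2$ we get
\[
\frac{\|v\|_V^2}{|v|_{p+1}^2}\le\frac{(t_1^2+t_2^2)S+(2t_1t_2+o(1))\Psi(2L)}{\big((t_1^{p+1}+t_2^{p+1})S+p(t_1^pt_2+t_1t_2^p)\Psi(2L)\big)^{2/(p+1)}}.
\]
Without the terms in $\Psi$, the quotient has a strict maximum at $t_1=1/2$, corresponding to the level $2c_\infty$. Near $t_1=1/2$ these terms lower it, since $2p/(p+1)>1$.

So the radial projections of the functions $v$ on $\cM$ form an $N$-disc in $\cM^b$, for some regular value $b\in(a,2c_\infty)$. Its boundary $t_1=0$ lies in $\cM^a$, and $\beta$ has degree one on it. Therefore $H_N(\cM^b,\cM^a)\ne0$. The critical points below $b$ do not change sign, so they are finitely many. By the Morse inequalities one of them has a nontrivial critical group. Since $I$ is even, we may take it positive.
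\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
If the first alternative fails, let $u_0$ be given by Lemma \ref{le:u0}. By Lemma \ref{le:red} it suffices to find a critical point of $\Phi$ for all large $n$.

By the shifting theorem \cite{Ch}, $0$ is an isolated critical point of $\varphi$ and $C_*(\varphi,0)\ne0$. Let $B\subset\cN$ be a closed ball centered at $0$, of radius at most $r_0$, containing no other critical point. The only complete orbit of $-\n\varphi$ in $B$ is $0$. By Ascoli's theorem there is $\nu>0$ such that no curve $z\colon\R\to B$ with $\|\dot z+\n\varphi(z)\|\le\nu$ touches $\de B$.

Suppose that $\Phi$ has no critical point in the compact set $\mathcal B=B\times D\times SO(N)$. After a $C^1$-small perturbation we may assume that $\Phi$ is smooth, keeping this property, \eqref{dz} and the inequalities of Theorem \ref{th:e1}. Consider the linear homotopy from $-\n\Phi$ to the field
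\[
(\dot z,\dot y',\dot y'',\dot R)=(-\n\varphi(z),\,y',\,-y'',\,0).
\]
By Theorem \ref{th:e1}, all these fields point strictly outward where $|y'|=\rho/10$, and strictly inward where $|y''|=\rho/10$. By \eqref{dz} and the choice of $\nu$, their complete orbits in $\mathcal B$ do not touch $\de B$. So $\mathcal B$ is an isolating neighborhood along the homotopy, and the Conley index does not change \cite{Co}.

The homology of the index of an isolated critical point is given by its critical groups. So, for the product field, the homology of the index is $C_*(\varphi,0)\otimes H_*(SO(N))$ shifted by two, which is not zero. Hence $-\n\Phi$ has a complete orbit in $\mathcal B$. Its limit points are critical, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We take $u_0=0$ and $M=3+26A\Lambda$. By Lemma \ref{le:red} it suffices to show that, for large $n$, the function $F\ge0$ of Theorem \ref{th:e0} has a critical point in $\A$. Let
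\[
t_1=e^{-13A\ell},\qquad\mathcal O=\{g\in\A:F(g)<t_1\}.
\]

First, $F$ is larger than $2t_1$ near $\de\A$. Indeed, let $g\in\A$ and $\mathfrak a(g)\ge\frac12e^{-A\ell}$. By Lemma \ref{le:pt}, the subset of $\{\delta<3A\ell\}$ where $|U|<e^{-2A\ell}W(\delta)$ has measure $o(e^{-A\ell})$. Since $h$ is bounded,
\[
J\ge\tfrac14e^{-5A\ell}W(3A\ell)^2\ge e^{-12A\ell},
\]
and so $F(g)>2t_1$.

Next, if $d\ge n$, then \eqref{pt} and the decay of $h$ give
\[
\mathfrak a(g)+J+J_0\le n^2d^{-M}\le t_1/n.
\]
Hence all these positions belong to $\mathcal O$, and $F\to0$ as $|y|\to\infty$. In particular $\mathcal O$ contains all the positions with $y'=0$. The two estimates also show that $\{g\in\A:t\le F\le2t_1\}$ is compact for every $t>0$.

The map $g\mapsto\varrho g=(\varrho y,\varrho R)$ does not change $U_g$, $T_g$ and $\delta_g$. So it preserves $\A$ and $F$. Suppose that $F$ has no critical point. Then $F>0$, and there is a $\varrho$-equivariant smooth vector field on $\A$ along which the derivative of $F$ is positive. Following its flow from each point of $\mathcal O$ until $F=t_1$, we obtain an equivariant retraction of $\cG$ onto $\cG\setminus\mathcal O$. Composing with $y'/|y'|$, we get a continuous map
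\[
\Theta\colon\cG\to S^1,\qquad\Theta(\varrho g)=e^{\mathrm i\pi/4}\Theta(g).
\]
The set $\{P_1\}\times SO(N)$ does not meet $\A$, so $\Theta$ is constant on it. This set is a deformation retract of $\cG$. Therefore $\Theta=e^{\mathrm i\vartheta}$ for a continuous function $\vartheta\colon\cG\to\R$. Since $\cG$ is connected, $\vartheta(\varrho g)-\vartheta(g)$ is a constant in $\pi/4+2\pi\mathbb Z$, hence nonzero. Adding this identity at $g,\varrho g,\dots,\varrho^7g$ contradicts $\varrho^8=\mathrm{Id}$.
\end{proof}

\end{document}
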